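\documentclass[11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\M}{\tilde{\mathscr M}}

\title{KAM circles and the regular points of the devil's staircase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Aubry--Mather theory, devil's staircase, twist map, KAM circle, Frenkel--Kontorova model}
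\subjclass[2020]{37J40, 37J51, 37E40}

\begin{document}
\begin{abstract}
We show that the KAM circles of a smooth twist map can be read off its devil's staircase, the graph of the rotation number as a function of the cohomology class. If the staircase has a Taylor expansion of a fixed finite order, with positive slope, at a class with irrational rotation number, then the Mather set of this class is a smooth invariant circle. The map need not be close to integrable. As a consequence, a Diophantine number is the rotation number of a KAM circle if and only if Mather's $\beta$-function is smooth and not flat at that point. We also prove that almost every class around which the steps have sufficiently small polynomial density carries a KAM circle. Under a summability condition on the steps, the staircase is therefore complete exactly when the KAM classes have measure zero.
\end{abstract}
\maketitle
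\tableofcontents

\section{Introduction}
Aubry--Mather theory assigns to every rotation number a minimizing invariant set of a twist map. It records the actions of these sets in a convex function $\beta$, with Legendre transform $\alpha$. Close to an integrable map, KAM theory shows that most of these sets are smooth circles. Far from integrability they may be smooth circles, rough circles or Cantor sets. The theme of this paper is that the KAM circles can be recognized from $\alpha$ alone, at any distance from integrability.

\subsection{The devil's staircase and the breaking of analyticity}

\subsubsection{The staircase}
In the Frenkel--Kontorova model, a chain of atoms has energy
\[
\sum_n \tfrac12(x_{n+1}-x_n)^2+V(x_n),\qquad V(x+1)=V(x).
\]
Its equilibria are the orbits of a standard map. The mean spacing of the ground state at chemical potential $c$ is $\rho(c)=D\alpha(c)$. The function $\rho$ is continuous and nondecreasing, and typically has a horizontal \emph{step} at every rational value. Aubry \cite{Au78,Au83} called its graph the devil's staircase, and called it \emph{complete} when $\rho'=0$ almost everywhere. In his picture an incommensurate ground state either slides along a smooth invariant circle or is pinned on a Cantor set. The two regimes are separated by the \emph{transition by breaking of analyticity}.

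\subsubsection{From the dynamics to the staircase}
Each regime leaves a trace in the staircase. Shi and Xue \cite{SX} proved Aubry's conjecture \cite{Au92} that the staircase is complete when the Mather sets are uniformly hyperbolic. Their proof shows that $\beta$ is exponentially flat in this case. They also proved that a set of KAM circles with rotation numbers of positive measure makes the staircase incomplete. Along KAM circles $\beta$ is smooth in the sense of Whitney, and its Taylor coefficients are those of the Birkhoff normal form; see \cite{Po,Si,CMSS}, and \cite{He} for recent work on these jets.

\subsubsection{From the staircase to the dynamics}
Less is known in the opposite direction. Mather \cite{Ma90} and Bangert \cite{Ba94} proved that $\beta$ is differentiable at a rational number exactly when there is an invariant circle of periodic points. Hence a staircase without any step comes from a continuous foliation by invariant circles. Massart and Sorrentino \cite{MS} extended this to autonomous Lagrangians on surfaces, and asked more generally what the regularity of $\beta$ implies for the dynamics.

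At an irrational number $\beta$ is always differentiable, and the nearby rational circles are typically all broken. Mather's criterion \cite{Ma86} for an irrational circle uses the actions of minimax orbits, which do not enter the definition of $\beta$. The experiments of MacKay, Meiss and Percival \cite{MMP} suggest that the steps fill all the room left by the invariant circles. However, we know of no earlier result that produces an irrational invariant circle from the behaviour of $\beta$ at one point.

\subsection{The main theorems}
Let $H(t,x,p)$ be a $C^\infty$ Hamiltonian on $\T\times T^*\T$ with $H_{pp}>0$, superlinear in $p$ and with complete flow. By Moser's theorem \cite{Mo}, this setting includes smooth exact twist maps. We write $\M(c)\subset\T\times T^*\T$ for the Mather set of the class $c$, and
\[
\rho=D\alpha,\qquad \cL=\rho^{-1}(\Q).
\]
The classes in $\cL$ are called \emph{locked}. We say that $c$ is a \emph{KAM class} if $\M(c)$ is the graph of a $C^\infty$ function on $\T^2$ and the time-one map on it is $C^\infty$ conjugate to a Diophantine rotation.

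\begin{The}\label{ThmMain}
Suppose that $\rho(c_0)$ is irrational and that, for some polynomial $P$ with $P'(0)>0$,
\[
\rho(c_0+s)=P(s)+O(s^{20})\qquad\text{as } s\to0^+ .
\]
Then $\M(c_0)$ is the graph of a $C^\infty$ function on $\T^2$. The time-one map on it is conjugate to a rotation by a $C^{1+\gamma}$ diffeomorphism, for some $\gamma>0$. If $\rho(c_0)$ is Diophantine, then $c_0$ is a KAM class.
\end{The}

The existence of the circle requires neither a small parameter nor an arithmetic condition. Its smoothness is a further conclusion, since smooth twist maps can have nondifferentiable irrational invariant graphs \cite{Wa}.

Call $\beta$ \emph{smooth at} $\omega$ if it has Taylor expansions of all orders at $\omega$, and \emph{flat at} $\omega$ if these expansions are all affine.

\begin{The}\label{ThmKAM}
Let $\omega=\rho(c_0)$ be Diophantine. The following are equivalent.
\begin{enumerate}
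\item $c_0$ is a KAM class.
\item $\beta$ is smooth and not flat at $\omega$.
\item $\rho$ satisfies the hypothesis of Theorem \ref{ThmMain} at $c_0$.
\end{enumerate}
In particular, two systems with the same $\beta$-function have KAM circles with the same rotation numbers.
\end{The}

Thus the breakup of a KAM circle is always visible in the ground state energy: once the circle is gone, $\beta$ is either flat or not smooth at $\omega$. The next theorem uses only the steps of the staircase.

\begin{The}\label{ThmSteps}
Almost every class $c$ such that
\begin{equation}\label{eq:density}
\bigl|\cL\cap[c-\delta,c+\delta]\bigr|=O(\delta^{36})\qquad\text{as }\delta\to0
\end{equation}
is a KAM class.
\end{The}

\begin{The}\label{ThmComplete}
Suppose that the steps $J$ meeting $[c_1,c_2]$ satisfy $\sum_J|J|^{1/37}<\infty$. Then almost every class in $[c_1,c_2]$ is locked or is a KAM class. The staircase is complete on $[c_1,c_2]$ if and only if the KAM classes in this interval have measure zero.
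\end{The}

Under uniform hyperbolicity there are no KAM circles, and the flatness estimate of \cite{SX} makes the steps exponentially small in the denominator. So for smooth Hamiltonians Theorem \ref{ThmComplete} includes the completeness theorem of \cite{SX}.

\begin{Rem}
The exponents $20$, $36$ and $1/37$ have not been optimized. It is natural to conjecture that, for every smooth twist map, almost every class is locked or is a KAM class. We do not prove this. At almost every unlocked class, Lebesgue's density theorem gives only $o(\delta)$ in \eqref{eq:density}. In particular, we do not settle completeness for the standard map at all parameters beyond the breakup of the last circle.
\end{Rem}

The proofs rest on a sum rule, which compares an area under the graph of $\alpha$ with a cubic integral of the difference of two weak KAM solutions. It comes from the div--curl identity used for scalar conservation laws by Tartar \cite{Ta} and Golse--Perthame \cite{GP}. We use it in the spirit of Hopf's integral argument \cite{Ho}. Difference quotients of weak KAM solutions in $c$ were studied by Evans and Gomes \cite{EG}, and their ordering by Arnaud and Zavidovique \cite{AZ}. The last step raises the regularity of an invariant circle. Results of this kind, starting from a $C^{2+\varepsilon}$ curve with good rotation number, go back to Katznelson and Ornstein \cite{KO}.

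Section \ref{sec:pre} collects preliminaries. Section \ref{sec:circle} deduces the main theorems from four propositions, and proves the two that construct the circle. Section \ref{sec:smooth} proves the other two, which concern smoothness.

\section{Preliminaries}\label{sec:pre}
Classes range over a fixed compact interval, and curves are lifted to $\R$. We write $C$ for constants that depend only on $H$, on this interval, and on the constants in the hypotheses of the statement being proved.

\subsection{Aubry--Mather theory}
We use the following classical facts \cite{Ba88,Ba94,Ma90,MF}.
\begin{The}\label{thm:AM}\
\begin{enumerate}
\item The function $\rho$ is continuous and nondecreasing, and takes each irrational value exactly once.
\item Two different minimizers meet at most once, provided that one of them is defined on $\R$ or that both are defined on $(-\infty,t]$.
\item If $\rho(c)=z/q$ in lowest terms, then $\M(c)$ contains an orbit with $\gamma(t+q)=\gamma(t)+z$. It satisfies $\gamma(t+k)-l>\gamma(t)$ whenever $kz-lq>0$.
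\item If $\rho(c)$ is irrational, each time section of $\M(c)$ is a Lipschitz graph over $\T$ or over a Cantor set. The return map on it is minimal and has rotation number $\rho(c)$.
\end{enumerate}
\end{The}

\subsection{Weak KAM solutions}
For each $c$ fix a backward weak KAM solution $u_c$ on $\T^2$; see \cite{Be}. Put
\[
U_c(t,x)=cx-\alpha(c)t+u_c(t,x),\qquad p_c=\partial_xU_c .
\]
The function $U_c$ is Lipschitz, is semiconcave in $x$, and solves $\partial_tU_c+H(t,x,p_c)=0$ almost everywhere. For definiteness, $p_c$ is the left derivative.

\begin{Lem}\label{lem:wk}
There is $K\geqslant1$ with the following properties.
\begin{enumerate}
\item For all classes $a,b$, the function $U_b-U_a$ is nonincreasing along the orbits in $\M(a)$.
\item $|p_c|\leqslant K$, and $p_c(t,x')\leqslant p_c(t,x)+K(x'-x)$ for $x'>x$.
\item If $(t,y,\eta)\in\M(c)$, then $|p_c(t,x)-\eta|\leqslant K|x-y|$ for all $x$.
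\item If $\rho(a)<\rho(b)$, then $p_a\leqslant p_b$.
\end{enumerate}
\end{Lem}
\begin{proof}
The increment of $U_b$ along any curve is at most the action of the curve. The increment of $U_a$ along an orbit in $\M(a)$ equals the action. This gives (1). Item (2) is the uniform Lipschitz and semiconcavity estimate.

For (3), follow the orbit of $(t,y,\eta)$ for a unit time. The minimal action to its endpoint is semiconcave in the initial point, so $U_c(t,\cdot)$ is touched from below at $y$ by a semiconvex function. Hence
\[
|U_c(t,x)-U_c(t,y)-\eta(x-y)|\leqslant C|x-y|^2,
\]
and (3) follows from (2) after enlarging $K$.

For (4), take backward calibrated curves for $a$ and $b$ ending at a common point of differentiability. They have rotation numbers $\rho(a)<\rho(b)$ and cannot meet again. So the second lies to the left of the first, and arrives with larger momentum; compare \cite{AZ}.
\end{proof}

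\subsection{Farey partitions}
A \emph{window} is an interval $I=[a,b]$ of classes with $|I|\leqslant1$ and $\rho(a)<\rho(b)$. Fix an integer $Q$. For every fraction strictly between $\rho(a)$ and $\rho(b)$ with denominator at most $Q$, choose a class with this rotation number. These classes cut $I$ into pieces $I_i$, which form a \emph{Farey partition}. The pieces containing $a$ or $b$ are the \emph{end pieces}. The endpoints of any other piece, called \emph{interior}, have rotation numbers $z_i/q_i<z_i'/q_i'$ with
\[
\frac{z_i'}{q_i'}-\frac{z_i}{q_i}=\frac1{q_iq_i'},\qquad q_i+q_i'>Q .
\]

\begin{defn}
The \emph{defect} of a window $I$ is
\[
\kappa(I)=\inf\Bigl\{\max_i|I_i|+\sum_{I_i\text{ interior}}|I_i|\Bigl(\frac1{q_i}+\frac1{q_i'}\Bigr)\Bigr\},
\]
where the infimum is over all $Q$ and all Farey partitions.
\end{defn}

\begin{Lem}\label{lem:farey}
Let $I$ be a window.
\begin{enumerate}
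\item $\kappa(I)\leqslant3|\cL\cap I|$.
\item Let $0<\delta\leqslant1/2$. Suppose that $\rho$ varies by at most $1$ on $I$, and that
\[
c'-c\leqslant A\bigl(\rho(c')-\rho(c)+\delta^{20}\bigr)\qquad\text{for all }c<c'\text{ in }I .
\]
Then $\kappa(I)\leqslant C\delta^9$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $Q\to\infty$. Any limit of pieces is an interval on which $\rho$ is constant, so $\limsup\max|I_i|\leqslant|\cL\cap I|$. The sum in the definition is the integral over $I$ of a function with values in $[0,2]$. This function tends to zero at every class with irrational rotation number. Dominated convergence gives the claim.

(2) Take $Q=\lceil\delta^{-10}\rceil$. Every piece has length at most $A(1/Q+\delta^{20})$. Assign each interior piece to the smaller of its two denominators, say $q$. The other one exceeds $Q/2$, and at most $2(q+1)$ pieces are assigned to $q$. So the sum is at most
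\[
\sum_{q\leqslant Q}2(q+1)\,A\Bigl(\frac2{qQ}+\delta^{20}\Bigr)\frac2q\leqslant C\Bigl(\frac{\log Q}{Q}+Q\delta^{20}\Bigr)\leqslant C\delta^9. \qedhere
\]
\end{proof}

\section{Invariant circles at regular points of the staircase}\label{sec:circle}

\subsection{The proof of the main theorems}
For a window $I=[a,b]$ we define two nonnegative functions on $\T^2$:
\[
w_I=p_b-p_a,\qquad \ell_I(t,x)=\int_{p_a(t,x)}^{p_b(t,x)}H_{pp}(t,x,p)^{1/3}\,dp .
\]
The second is the affine length of an arc of the graph of $H(t,x,\cdot)$. Both are additive in $I$, they are comparable, and $\int_\T w_I\,dx=|I|$ at every time. Let
\begin{equation}\label{eq:area}
\cA(I)=\int_a^b\Bigl(c-\frac{a+b}2\Bigr)\rho(c)\,dc\leqslant|I|^2\bigl(\rho(b)-\rho(a)\bigr)
\end{equation}
be the area between the graph of $\alpha$ and its chord over $I$.

\begin{Pro}[Sum rule]\label{pro:sum}
For every window $I$,
\begin{equation}\label{eq:sum}
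\Bigl|\int_{\T^2}\ell_I^3-12\cA(I)\Bigr|\leqslant C\bigl(\cA(I)^{3/2}+\kappa(I)^{1/2}\bigr).
\end{equation}
Moreover, for every $t$ there is a function $\hat\ell_I(t,\cdot)$, with Lipschitz constant at most $C$, such that $0\leqslant\hat\ell_I\leqslant\ell_I$ and $\int_\T(\ell_I-\hat\ell_I)\,dx\leqslant C\kappa(I)^{1/2}$.
\end{Pro}

Let $I'$ and $I''$ be the left and right halves of $I$, and put
\[
\cQ(I)=4\cA(I')+4\cA(I'')-\cA(I).
\]
This linear functional of $\rho$ vanishes on polynomials of degree at most two. Explicitly,
\begin{equation}\label{eq:kernel}
\cQ([c,c+\delta])=\int_0^\delta k_\delta(s)\rho(c+s)\,ds,\qquad |k_\delta|\leqslant2\delta,\qquad\int_0^\delta k_\delta(s)s^j\,ds=0\quad(j=0,1,2).
\end{equation}
Suppose that $I$ has length $\delta$, and that $I,I',I''$ are windows with defect $O(\delta^9)$. For $u,v\geqslant0$ we have
\[
4u^3+4v^3-(u+v)^3=3(u-v)^2(u+v)\geqslant3|u-v|^3 .
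\]
Apply this with $u=\ell_{I'}$ and $v=\ell_{I''}$, and use \eqref{eq:sum} for the three windows. We obtain the key inequality
\begin{equation}\label{eq:key}
0\leqslant\int_{\T^2}|\ell_{I'}-\ell_{I''}|^3\leqslant\cR(I):=4\cQ(I)+C\bigl(\cA(I)^{3/2}+\delta^{9/2}\bigr).
\end{equation}
Its right side is determined by the staircase.

\begin{Pro}[The circle]\label{pro:circle}
Let $\rho(c_0)$ be irrational, $\delta_k=2^{-k}$ and $I_k=[c_0,c_0+\delta_k]$. Suppose that for some $\varepsilon\in(0,1/4]$,
\[
\kappa(I_k)=O(\delta_k^9),\qquad\int_{\T^2}|\ell_{I_k'}-\ell_{I_k''}|^3=O(\delta_k^{4+2\varepsilon}).
\]
Then, for some $t$ and some $\gamma>0$, the time-$t$ section of $\M(c_0)$ is a graph over $\T$ whose return map is $C^{1+\gamma}$ conjugate to a rotation.
\end{Pro}

\begin{Pro}[Smoothness]\label{pro:smooth}
If the conclusion of Proposition \ref{pro:circle} holds, then $\M(c_0)$ is the graph of a $C^\infty$ function on $\T^2$.
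\end{Pro}

\begin{Pro}[Expansion]\label{pro:exp}
At a KAM class, $\alpha$ has Taylor expansions of all orders, with positive quadratic coefficient.
\end{Pro}

We also use the theorem of Herman and Yoccoz \cite{Yo}: a $C^\infty$ circle diffeomorphism with Diophantine rotation number is $C^\infty$ conjugate to a rotation.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
For large $k$, the intervals $I_k,I_k',I_k''$ are windows that satisfy Lemma \ref{lem:farey}(2) with $\delta=\delta_k$, because $P'(0)>0$. By \eqref{eq:area} and \eqref{eq:kernel},
\[
\cA(I_k)=O(\delta_k^3),\qquad\cQ(I_k)=O(\delta_k^5).
\]
So $\cR(I_k)=O(\delta_k^{9/2})$. Propositions \ref{pro:circle} and \ref{pro:smooth} give the smooth circle, and the Herman--Yoccoz theorem gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmKAM}]
Theorem \ref{ThmMain} shows that (3) implies (1). By Proposition \ref{pro:exp} and the Legendre transform, (1) implies (2).

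Assume (2). If $B$ is a Taylor polynomial of $\beta$ at $\omega$ with error $O(s^{2N})$, then convexity and difference quotients with increment $|s|^N$ give
\begin{equation}\label{eq:subgrad}
c=B'(s)+O(|s|^N)\qquad\text{whenever }\rho(c)=\omega+s .
\end{equation}
The first nonzero term of degree at least two in the expansion has even degree $j$ and positive coefficient. If $j=2$, inverting \eqref{eq:subgrad} gives (3).

Suppose that $j\geqslant4$, and put $e=1/(j-1)$. For some $b>0$,
\[
\rho(c_0+s)=\omega+(b+o(1))\operatorname{sgn}(s)|s|^e .
\]
Let $I=[c_0-\delta,c_0+\delta]$. By \eqref{eq:subgrad} with $N=20(j-1)$, Lemma \ref{lem:farey}(2) applies to $I$ and to its halves. Direct integration gives $\cA(I)=O(\delta^{2+e})$ and
\[
\cQ(I)=-\Bigl(\frac{2b(1-e)}{(1+e)(2+e)}+o(1)\Bigr)\delta^{2+e}.
\]
Hence $\cR(I)<0$ for small $\delta$, contradicting \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSteps}]
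Let $\cG_A$ be the set of $c\in[-A,A]$ such that, for all $\delta\leqslant1$,
\[
|\cL\cap[c-\delta,c+\delta]|\leqslant A\delta^{36},\qquad\rho(c+\delta)-\rho(c-\delta)\leqslant A\delta .
\]
Since $\rho$ is differentiable almost everywhere, almost every class satisfying \eqref{eq:density} belongs to some $\cG_A$. Fix $A$.

For small $\delta$, choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $\cG_A$, supported within distance $\delta^{1/4}$ of $\cG_A$, and satisfying $|\chi'''|\leqslant C\delta^{-3/4}$. Write $I(c)=[c,c+\delta]$. For $c$ in the support of $\chi$,
\[
|\cL\cap I(c)|\leqslant C\delta^9,\qquad\cA(I(c))\leqslant C\delta^{9/4}.
\]
So $I(c)$ and its halves are windows, and \eqref{eq:key} holds for them by Lemma \ref{lem:farey}(1). By \eqref{eq:area}, $\int\chi\,\cA(I(c))\,dc\leqslant C\delta^3$. Therefore
\[
\int\chi\,\cA(I(c))^{3/2}\,dc\leqslant C\delta^{33/8}.
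\]
By \eqref{eq:kernel} and Taylor's formula for $\chi$,
\[
\Bigl|\int\chi\,\cQ(I(c))\,dc\Bigr|=\Bigl|\int\rho(c)\int_0^\delta k_\delta(s)\chi(c-s)\,ds\,dc\Bigr|\leqslant C\delta^{5-3/4}.
\]
Since $\cR(I(c))\geqslant0$ on the support of $\chi$, we conclude that
\[
\int_{\cG_A}\cR(I(c))\,dc\leqslant C\delta^{4+1/8}.
\]
Summing over $\delta=\delta_k$ shows that $\cR([c,c+\delta_k])=O(\delta_k^{4+1/10})$ for almost every $c\in\cG_A$. Propositions \ref{pro:circle} and \ref{pro:smooth} apply to every such $c$ with irrational rotation number.

It remains to see that $\rho(c)$ is Diophantine for almost every $c\in\cG_A$. For $c\in\cG_A$ we have $\cA(I(c))=O(\delta^3)$, while H\"older's inequality gives $\int\ell_{I(c)}^3\geqslant\delta^3/C$. By \eqref{eq:sum} and \eqref{eq:area}, $\rho(c+\delta)-\rho(c)\geqslant\delta/C$ for small $\delta$. So $\rho'>0$ almost everywhere on $\cG_A$. For a continuous monotone function, $\int_{\rho^{-1}(N)}\rho'\leqslant|N|$ for every Borel set $N$. Apply this to the null set of numbers that are not Diophantine.
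\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmComplete}]
By the Borel--Cantelli lemma, almost every $c\in(c_1,c_2)\setminus\cL$ satisfies $\operatorname{dist}(c,J)>|J|^{1/37}$ for all but finitely many of the steps $J$. For small $\delta$, each step meeting $[c-\delta,c+\delta]$ then has length at most $\delta^{37}$. Their total length is at most $\delta^{36}\sum_J|J|^{1/37}$, so Theorem \ref{ThmSteps} applies. Finally, $\rho'=0$ almost everywhere on $\cL$, and $\rho'>0$ at every KAM class by Theorem \ref{ThmKAM}.
\end{proof}

\subsection{The sum rule}
\subsubsection{Idea for proving Proposition \ref{pro:sum}}
Three weak KAM solutions determine, at each $(t,x)$, a triangle inscribed in the graph of $H(t,x,\cdot)$. Its mean area is exactly the area of the corresponding triangle inscribed in the graph of $\alpha$. As in Archimedes' quadrature of the parabola, we exhaust the region under a chord by such triangles. The procedure leaves a remainder where $c\mapsto p_c(t,x)$ jumps, which happens when a shock passes through $(t,x)$. Periodic minimizers confine the shocks to small cells, and this bounds the remainder by the defect.

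\subsubsection{The cells of a periodic minimizer}
Let $[a,b]$ be an interior piece of a Farey partition, with $\rho(a)=z/q$ and $\rho(b)=z'/q'$. Fix a periodic orbit in $\M(a)$. At each time $t$, its $q$ points cut $\T$ into intervals, which we call \emph{cells}.

\begin{Lem}\label{lem:cell}
Let $w=p_b-p_a$. For every cell $G$ at time $t$,
\begin{equation}\label{eq:mass}
\int_Gw(t,x)\,dx\leqslant(b-a)\Bigl(\frac1q+\frac1{q'}\Bigr).
\end{equation}
If $(t,y,\eta)$ is a point of the orbit, then for all $x$,
\begin{equation}\label{eq:height}
w(t,x)\leqslant2K|x-y|+2\sqrt{K(b-a)} .
\end{equation}
\end{Lem}
\begin{proof}
Put $\Phi=U_b-U_a$. For integers $k,l$,
\[
\Phi(t+k,x+l)=\Phi(t,x)+l(b-a)-k(\alpha(b)-\alpha(a)).
\]
Let $\gamma$ be the lift of the orbit through the left endpoint of $G$. Choose $0\leqslant k<q$ and $l$ with $kz-lq=1$. The point $y'=\gamma(t+k)-l$ belongs to the lifted orbit and lies to the right of $\gamma(t)$, so $G\subset[\gamma(t),y']$. By Lemma \ref{lem:wk}(1),
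\[
\Phi(t,y')-\Phi(t,\gamma(t))\leqslant k(\alpha(b)-\alpha(a))-l(b-a)\leqslant(b-a)\Bigl(\frac{kz'}{q'}-l\Bigr)=(b-a)\Bigl(\frac1q+\frac k{qq'}\Bigr).
\]
This proves \eqref{eq:mass}.

For \eqref{eq:height}, put $\lambda=w(t,x)-2K|x-y|$, and assume $\lambda>0$. Lemma \ref{lem:wk}(2) for $p_b$ and Lemma \ref{lem:wk}(3) for $p_a$ give $w(t,x-s)\geqslant\lambda-2Ks$ for $s\geqslant0$. Integrating over $0\leqslant s\leqslant\lambda/2K\leqslant1$ yields $\lambda^2/4K\leqslant b-a$.
\end{proof}

\subsubsection{Proof of Proposition \ref{pro:sum}}
Let $I=[a,b]$ and $w=w_I$. Fix a Farey partition of $I$, and let $\kappa$ be the corresponding value of the expression defining $\kappa(I)$. All constants below are independent of the partition, so it suffices to prove the estimates with $\kappa$ in place of $\kappa(I)$. We may assume $\kappa\leqslant1$, since the trivial partition is allowed for any window containing no integer rotation number in its interior, and in the remaining cases $\kappa\leqslant3$ only changes the constants.

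\smallskip
\emph{Step 1: exhaustion by triangles.} Let $\cA_H(p,p')$ be the area between the graph of $H(t,x,\cdot)$ and its chord over $[p,p']$. Define
\[
E(a,b)=\int_{\T^2}\cA_H(p_a,p_b)-\cA([a,b]).
\]
We claim that $E$ is additive along the partition. Let $a<c<b$ have increasing rotation numbers, and put $\Phi=U_c-U_a$ and $\Psi=U_b-U_c$. By the Hamilton--Jacobi equation, almost everywhere
\[
\Phi_t\Psi_x-\Phi_x\Psi_t=2\bigl(\cA_H(p_a,p_b)-\cA_H(p_a,p_c)-\cA_H(p_c,p_b)\bigr).
\]
The functions $\Phi,\Psi$ are Lipschitz with periodic gradients. So the mean of their Jacobian is the Jacobian of their mean gradients, which equals $2(\cA([a,b])-\cA([a,c])-\cA([c,b]))$. This proves the claim.

For an interior piece, sum over the cells using Lemma \ref{lem:cell}. Since $\sum_G|G|^2\leqslant1$,
\[
\int_\T w_{I_i}^3\,dx\leqslant C\sum_G\bigl(|G|^2+|I_i|\bigr)\int_Gw_{I_i}\,dx\leqslant C|I_i|\Bigl(\frac1{q_i}+\frac1{q_i'}\Bigr)+C|I_i|^2 .
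\]
For an end piece, $\int_\T w_{I_i}^3\,dx\leqslant C|I_i|\leqslant C\kappa$. Also $\cA_H(p,p')$ is comparable to $(p'-p)^3$, and $\cA(I_i)\leqslant C|I_i|^2$. Summing over the pieces gives
\begin{equation}\label{eq:E}
|E(a,b)|\leqslant C\kappa,\qquad\int_{\T^2}w^3\leqslant C(\cA(I)+\kappa).
\end{equation}

\smallskip
\emph{Step 2: a Lipschitz approximation.} Let $Z_t\subset\R^2$ be the set of lifted points $(y,\eta)$ such that $(t,y,\eta)\in\M(c)$ for some $c$ with $\rho(a)<\rho(c)<\rho(b)$. For these points, Lemma \ref{lem:wk}(3) and (4) give
\begin{equation}\label{eq:cones}
p_b(t,x)\geqslant\eta-K|x-y|,\qquad p_a(t,x)\leqslant\eta+K|x-y| .
\end{equation}
Define
\[
\Gamma^+(x)=\sup_{Z_t}\bigl(\eta-2K|x-y|\bigr),\qquad\Gamma^-(x)=\inf_{Z_t}\bigl(\eta+2K|x-y|\bigr).
\]
These functions are periodic and $2K$-Lipschitz, with $\Gamma^+\leqslant p_b$ and $\Gamma^-\geqslant p_a$. Put
\[
\hat w=(\Gamma^+-\Gamma^-)_+,\qquad\hat\ell_I=\Bigl(\int_{\Gamma^-}^{\Gamma^+}H_{pp}^{1/3}\,dp\Bigr)_+ .
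\]
Then $\hat\ell_I$ is Lipschitz in $x$, and $0\leqslant\ell_I-\hat\ell_I\leqslant C(w-\hat w)$.

The band $\{p_a\leqslant p\leqslant p_b\}$ at time $t$ is the union of the bands of the pieces. Let $r=\sqrt\kappa$. Remove the bands of the end pieces. From the band of each interior piece, remove the part above the cells longer than $r$; there are at most $1/r$ such cells. By \eqref{eq:mass}, the area removed is at most $2\kappa+\kappa/r$.

For every remaining point $(x,p)$, \eqref{eq:height} and Lemma \ref{lem:wk}(3) provide $(y,\eta)\in Z_t$ with $|x-y|\leqslant r$ and $|p-\eta|\leqslant Cr$. Thus $\Gamma^-(x)-Cr\leqslant p\leqslant\Gamma^+(x)+Cr$, and the remaining area is at most $\int\hat w+Cr$. Consequently
\begin{equation}\label{eq:L1}
\int_\T(w-\hat w)\,dx\leqslant C\sqrt\kappa\qquad\text{for every }t .
\end{equation}
This proves the second assertion of the proposition.

\smallskip
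\emph{Step 3: the height of the band.} We claim that
\begin{equation}\label{eq:sup}
(\sup\hat w)^4\leqslant C\int_{\T^2}w^3 .
\end{equation}
Suppose that $\hat w(t,x)>\lambda>0$. Then there are two points of $Z_t$ with $\eta'-\eta>\lambda+2K|y'-y|$. Their distance in phase space is at most $2(\eta'-\eta)$. Follow their orbits. By Gronwall's inequality there is $\tau\in(0,1)$, independent of the points, such that
\[
\eta'(s)-\eta(s)-K|y'(s)-y(s)|\geqslant\lambda/4\qquad\text{for }t\leqslant s\leqslant t+\tau .
\]
By \eqref{eq:cones}, $w(s,x)\geqslant\lambda/4-2K|x-y(s)|$ for these $s$ and all $x$. Integration proves \eqref{eq:sup}.

\smallskip
\emph{Step 4: conclusion.} Expanding at the midpoint of $[p_a,p_b]$ gives
\[
12\cA_H(p_a,p_b)=\ell_I^3+O(w^5).
\]
By considering the cases $w\leqslant2\hat w$ and $w>2\hat w$, we see that $w^5\leqslant4\hat w^2w^3+C(w-\hat w)$. Hence \eqref{eq:E}, \eqref{eq:L1} and \eqref{eq:sup} yield
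\[
\int_{\T^2}w^5\leqslant C\bigl(\cA(I)^{3/2}+\sqrt\kappa\bigr).
\]
Together with the bound on $E(a,b)$, this proves \eqref{eq:sum}. \qed

\subsection{Construction of the circle}
We show that the difference quotients of $p_c$ at $c_0$ converge to a continuous invariant density. Such a density cannot be carried by a Cantor set.

\begin{proof}[Proof of Proposition \ref{pro:circle}]
Put $\omega=\rho(c_0)$, $n_k=\ell_{I_k}/\delta_k$ and $\hat n_k=\hat\ell_{I_k}/\delta_k$. Since $I_k'=I_{k+1}$,
\[
n_k-n_{k+1}=(\ell_{I_k''}-\ell_{I_k'})/\delta_k .
\]
The hypothesis implies that $\sum_k\delta_k^{-1-\varepsilon}\int_{\T^2}|n_k-n_{k+1}|^3$ converges. So there is a time $t$, fixed from now on, at which
\[
\int_\T|n_k-n_{k+1}|^3\,dx=O(\delta_k^{1+\varepsilon}).
\]
Proposition \ref{pro:sum} and the boundedness of $\ell_{I_k}$ give $\int_\T|n_k-\hat n_k|^3\,dx=O(\delta_k^{3/2})$. Thus $f_k=\hat n_k-\hat n_{k+1}$ also satisfies $\int_\T|f_k|^3=O(\delta_k^{1+\varepsilon})$.

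The supremum and the Lipschitz constant of $f_k$ are $O(1/\delta_k)$. Hence $|f_k|\geqslant\frac12\|f_k\|_\infty$ on an interval of length at least $\delta_k\|f_k\|_\infty/C$, and therefore
\[
\|f_k\|_\infty=O(\delta_k^{\varepsilon/4}).
\]
It follows that $\hat n_k$ converges uniformly to a function $n$ satisfying
\[
|n(x)-n(y)|\leqslant C\bigl(\delta_k^{\varepsilon/4}+|x-y|/\delta_k\bigr)\qquad\text{for all large }k .
\]
So $n$ is H\"older continuous. Moreover $n_k\to n$ in $L^1(\T)$ and $w_{I_k}\to0$ in measure. Consequently
\[
\frac{w_{I_k}}{\delta_k}\longrightarrow m:=\frac{n}{H_{pp}(t,x,p_{c_0})^{1/3}}\quad\text{in }L^1(\T),\qquad\int_\T m\,dx=1 .
\]

Let $X$ be a primitive of $m$. It is nondecreasing, and $X(x+1)=X(x)+1$. Up to additive constants, it is the uniform limit of $(U_{c_0+\delta_k}-U_{c_0})(t,\cdot)/\delta_k$. Let $\mathscr M\subset\R$ be the lifted projection of the time-$t$ section of $\M(c_0)$, and let $g$ be the lifted return map on $\mathscr M$. By Lemma \ref{lem:wk}(1),
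\[
X(g(x))-X(x)\leqslant\lim_k\frac{\alpha(c_0+\delta_k)-\alpha(c_0)}{\delta_k}=\omega\qquad(x\in\mathscr M).
\]
The left side is continuous, and has mean $\omega$ for any invariant probability measure. Since the return map is minimal, we obtain
\begin{equation}\label{eq:conj}
X\circ g=X+\omega\qquad\text{on }\mathscr M .
\end{equation}

The closed set $X(\mathscr M)$ is invariant under translation by $1$ and by $\omega$, so it is all of $\R$. Thus $X$ is constant on every gap of $\mathscr M$, and $n$ vanishes on the gaps. If $\mathscr M$ were a Cantor set, its gaps would be dense, and $n$ would vanish identically by continuity. This contradicts $\int m=1$. Hence $\mathscr M=\R$.

Now $p_{c_0}(t,\cdot)$ is Lipschitz, $m$ is H\"older continuous, and $g$ is bi-Lipschitz. Differentiating \eqref{eq:conj} gives $m/C\leqslant m\circ g\leqslant Cm$. The zero set of $m$ is therefore a proper closed invariant set, and it is empty by minimality. So $X$ is a $C^{1+\gamma}$ diffeomorphism that conjugates $g$ to a rotation.
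\end{proof}

\section{Smoothness of the circle and of the staircase}\label{sec:smooth}

\subsection{From a H\"older density to a smooth circle}
We prove Proposition \ref{pro:smooth}. Shift time so that $t=0$. Let $P$ be the Lipschitz function whose graph is the section of $\M(c_0)$, and let $h=X^{-1}$. Thus $h$ is a $C^{1+\gamma}$ diffeomorphism with $g(h(\theta))=h(\theta+\omega)$, and we may assume $\gamma\leqslant1$.

It suffices to prove that $P$ is smooth. Indeed, the flow then carries its graph to smooth curves that are Lipschitz graphs, and hence are smooth graphs.

We shall approximate $P$ on intervals of length $W$, to any power of $W$, by derivatives of the minimal action over long times. The estimates below concern $W\to0$ and are uniform in a base point $\theta$. The notation $O_\infty(\cdot)$ denotes a bound in every $C^k$ norm, with constants that may depend on $k$.

\subsubsection{The action near the circle}
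For an integer $T\geqslant1$, let $S_T(x,y)$ be the minimal action from $(0,x)$ to $(T,y)$. With $U=U_{c_0}(0,\cdot)$, put
\[
D_T(x,y)=S_T(x,y)-U(y)+U(x)+T\alpha(c_0)\geqslant0 .
\]
This vanishes when $y=g^T(x)$. A segment of a complete minimizer is the unique minimizer between its endpoints and has no conjugate points. Therefore $S_1$ is smooth near the graph of $g$, and $b=-\partial_{12}S_1$ does not vanish there. Both $D_1$ and its first derivatives vanish on that graph, so for nearby $\vartheta,\vartheta'$,
\[
D_1(h(\vartheta),h(\vartheta'+\omega))=\int_\vartheta^{\vartheta'}\!\int_\vartheta^vb(h(u),h(v+\omega))\,h'(u)h'(v+\omega)\,du\,dv .
\]
In particular $b>0$. Define
\[
a(\theta)=b(h(\theta),h(\theta+\omega))h'(\theta)h'(\theta+\omega),\qquad\frac1{\lambda_T(\theta)}=\frac1T\sum_{j=0}^{T-1}\frac1{a(\theta+j\omega)} .
\]
The numbers $\lambda_T(\theta)$ are bounded above and away from zero, independently of $T$.

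By Theorem \ref{thm:AM}(2), a minimizer from $h(\vartheta)$ to $h(\vartheta'+T\omega)$ stays between the orbits of $h(\vartheta)$ and $h(\vartheta')$. Suppose that $\vartheta$ and $\vartheta'$ lie within $2W$ of $\theta$. On this strip, the term of $D_T$ for the $j$th unit of time equals
\[
\tfrac12a(\theta+j\omega)(1+O(W^\gamma))
\]
times the squared increment of the phase. Minimizing the sum over the increments gives, uniformly in $T$,
\begin{equation}\label{eq:quad}
D_T(h(\vartheta),h(\vartheta'+T\omega))=\frac{\lambda_T(\theta)}{2T}(\vartheta'-\vartheta)^2\bigl(1+O(W^\gamma)\bigr).
\end{equation}

Use at time $j$ the affine coordinate
\[
\chi_j(\xi)=h(\theta+j\omega)+Wh'(\theta+j\omega)\,\xi .
\]
For $|\xi|\leqslant1$ we have $X(\chi_j(\xi))=\theta+j\omega+W\xi+O(W^{1+\gamma})$. Where the derivative exists, define
\[
G_T(\xi_-,\xi,\xi_+)=\frac T{W^2}\,\partial_\xi\Bigl[S_T\bigl(\chi_{-T}(\xi_-),\chi_0(\xi)\bigr)+S_T\bigl(\chi_0(\xi),\chi_T(\xi_+)\bigr)\Bigr]
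\]
and
\[
P_T(\xi)=-\partial_1S_T\bigl(\chi_0(\xi),\chi_T(0)\bigr).
\]

\subsubsection{Induction on the time scale}
\begin{Lem}\label{lem:ind}
Fix $j\geqslant0$. Put $n=\lfloor W^{-\gamma/6}\rfloor$, $T=n^j$ and $r=2^{-j}$. For small $W$, the function $S_T(\chi_0(\cdot),\chi_T(\cdot))$ is smooth on $[-r,r]^2$. Moreover, $G_T=O_\infty(1)$ on $[-r,r]^3$ and $P_T=O_\infty(1)$ on $[-r,r]$.
\end{Lem}
\begin{proof}
For $j=0$, the claim follows from the smoothness of $S_1$ and from $G_1(0,0,0)=0$.

Assume the claim for $j$. In the bracket defining $G_T$, we may replace $S_T$ by $D_T$, because the terms $U(\chi_0(\xi))$ cancel. By \eqref{eq:quad}, $\int_0^\xi G_T$ is therefore within $O(W^\gamma)$ of an explicit quadratic polynomial. All its derivatives are bounded. The interpolation inequality
\[
\|f\|_{C^k}\leqslant C\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}
\]
now gives
\begin{equation}\label{eq:G}
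G_T=\lambda_T(\theta-T\omega)(\xi-\xi_-)-\lambda_T(\theta)(\xi_+-\xi)+O_\infty(W^{\gamma/2}).
\end{equation}

Consider a minimizer from $\chi_0(\xi_0)$ to $\chi_{nT}(\xi_n)$, where $|\xi_0|,|\xi_n|\leqslant r/2$. It stays between two orbits on the circle, so its coordinates $\xi_i$ at the times $iT$ lie in $(-r,r)$. They satisfy
\[
G_T(\xi_{i-1},\xi_i,\xi_{i+1})=0\qquad(0<i<n),
\]
with base point $\theta+iT\omega$ in the $i$th equation. The linear part of this system is a discrete Sturm--Liouville operator with coefficients $\lambda_i=\lambda_T(\theta+iT\omega)$. With Dirichlet conditions, its inverse has norm $O(n^2)$ in the supremum norm.

Since $n^2W^{\gamma/2}\leqslant1/n\to0$, the solution in $[-r,r]^{n-1}$ is unique. By the implicit function theorem it depends smoothly on $(\xi_0,\xi_n)$, and differentiating the system gives
\[
\xi_i=\xi_0+(\xi_n-\xi_0)\frac{\sum_{l<i}\lambda_l^{-1}}{\sum_{l<n}\lambda_l^{-1}}+O_\infty(1/n).
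\]
Thus $S_{nT}$ is smooth on the smaller square, and
\[
\xi_1-\xi_0=O_\infty(1/n),\qquad\xi_n-\xi_{n-1}=O_\infty(1/n).
\]

The derivative of the minimal action at an endpoint is given by the momentum there. Hence
\[
G_{nT}(\xi_-,\xi,\xi_+)=n\,G_T(\xi_{-1},\xi,\xi_1),
\]
where $\xi_{\pm1}$ are the nodes next to $\xi$ on the two minimizers. By \eqref{eq:G}, the right side is $O_\infty(1)$.

Finally, by the definition of $G_T$,
\begin{equation}\label{eq:mom}
-\partial_1S_T\bigl(\chi_0(\xi),\chi_T(\xi_+)\bigr)=P_T(\xi)-\frac W{Th'(\theta)}\bigl[G_T(0,\xi,\xi_+)-G_T(0,\xi,0)\bigr].
\end{equation}
When $\xi_+$ is the first node of the minimizer from $\chi_0(\xi)$ to $\chi_{nT}(0)$, the left side is $P_{nT}(\xi)$. So $P_{nT}=O_\infty(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:smooth}]
Given $k$, choose $j$ so large that $T=n^j\geqslant W^{-k}$ for small $W$. For $|\xi|\leqslant r/2$, we have $g^T(\chi_0(\xi))=\chi_T(\xi_+)$ with $\xi_+=\xi+O(W^\gamma)$. For this $\xi_+$, the left side of \eqref{eq:mom} is $P(\chi_0(\xi))$. Therefore
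\[
|P(\chi_0(\xi))-P_T(\xi)|=O(W^{k+1}),\qquad P_T=O_\infty(1).
\]
Take $s=W^2$. The $k$th finite difference of $P$ with increment $s$, at the arbitrary point $h(\theta)$, is then
\[
O\bigl((s/W)^k+W^{k+1}\bigr)=O(s^{k/2}).
\]
A continuous periodic function with this property is of class $C^i$ for every integer $i<k/2$; see \cite[Chapter 2]{DL}. Since $k$ is arbitrary, $P$ is smooth.
\end{proof}

\subsection{The staircase at a KAM circle}
The last proposition is the classical normal form computation; compare \cite{Si}.

\begin{proof}[Proof of Proposition \ref{pro:exp}]
At a KAM class $c_0$, the solution $v_0=u_{c_0}$ is smooth. The vector field
\[
\mathcal D=\partial_t+H_p(t,x,p_{c_0})\partial_x
\]
is smoothly conjugate to a Diophantine linear flow on $\T^2$. Let $\mu$ be its invariant probability measure. For every smooth $F$, the equation $\mathcal Dv+F=\int F\,d\mu$ has a smooth solution.

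We seek $v=v_0+sv_1+\dots+s^Nv_N$ such that
\[
\partial_tv+H(t,x,c_0+s+\partial_xv)=\sum_{j=0}^Na_js^j+O(|s|^{N+1}).
\]
At order $j\geqslant1$ the equation reads $\mathcal Dv_j+F_j=a_j$, where $F_j$ is smooth and depends only on the earlier terms. It can therefore be solved. In particular,
\[
a_2=\frac12\int H_{pp}\,(1+\partial_xv_1)^2\,d\mu>0,
\]
because $\mu$ has full support and $1+\partial_xv_1$ has mean one. For any smooth $v$, the number $\alpha(c)$ lies between the minimum and the maximum of $\partial_tv+H(t,x,c+\partial_xv)$. Hence $\alpha(c_0+s)=\sum_{j\leqslant N}a_js^j+O(|s|^{N+1})$.
\end{proof}

\end{document}
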